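\documentclass[11pt]{amsart}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{amssymb,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{introcor}[introthm]{Corollary}
\newtheorem*{conjecture*}{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\kk}{\Bbbk}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}\newcommand{\cT}{\mathcal T}
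\newcommand{\cW}{\mathcal W}\newcommand{\fS}{\mathfrak S}
\newcommand{\geo}{\fS_{\mathrm{geo}}}
\newcommand{\Mor}{\mathbf M}
\newcommand{\DBimod}{\mathsf{DBimod}}
\newcommand{\Perf}{\mathsf{Perf}}
\newcommand{\Loc}{\mathsf{Loc}}
\newcommand{\DMod}{\mathsf{DMod}}
\newcommand{\Dcoh}[1]{D^b_{\mathrm{coh}}(\cD_{#1})}
\newcommand{\pro}{\nrightarrow}
\newcommand{\cell}{/\!\!/}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Coll}{Coll}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\coh}{coh}

\title[Smooth compactifications and a conjecture of Drinfeld]
{Adjoint bimodules, smooth categorical compactifications, and a conjecture of Drinfeld}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Drinfeld's conjecture that the dg category of coherent $\cD$-modules on a separated scheme of finite type in characteristic zero has a smooth categorical compactification. The compactification can be taken to be the derived category of a smooth projective variety.

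The main part of the paper takes place in the derived bicategory of dg bimodules, over an arbitrary field. We show that dg categories admitting a smooth compactification are closed under finite homotopy colimits. We then characterize them among homotopically finitely presented dg categories by one condition on the $K_0$-class of the diagonal. As an application, a smooth and proper dg category over a perfect field is geometric if and only if its motive is a summand of the motive of a smooth projective variety.
\end{abstract}

\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}

Let $\kk$ be a field (it will have characteristic zero in Section~\ref{sec:Dmod} and in Theorem~\ref{thm:orders}).

A \emph{smooth categorical compactification} of a dg category $\cA$ is a Morita equivalence between $\cA$ and a dg quotient $\cC/E$, where $\cC$ is smooth and proper and $E$ is a single perfect $\cC$-module (\cite[Definition 1.7]{Efi20a}). The basic example is the restriction of perfect complexes from a smooth proper variety to an open subset. A dg category with a smooth compactification is homotopically finitely presented in the sense of To\"en and Vaqui\'e~\cite{TV07}. Kontsevich asked whether the converse holds, and Efimov showed in \cite{Efi20b} that it does not.

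The existence of a compactification therefore has to be decided for each family of dg categories. In \cite{Efi20a}, Efimov constructed one for $D^b(\coh X)$, where $X$ is any separated scheme of finite type in characteristic zero, using the categorical resolutions of Kuznetsov and Lunts~\cite{KL15}. The same paper records the following problem.

\begin{conjecture*}[{Drinfeld; see \cite[Conjecture 1.11]{Efi20a}}]
For every separated scheme $X$ of finite type over a field of characteristic zero, the dg category $\Dcoh{X}$ of bounded complexes of coherent $\cD$-modules has a smooth categorical compactification.
\end{conjecture*}

For smooth projective $X$, the Rees algebra of $\cD_X$ gives a noncommutative projective bundle which does the job. This construction is familiar, for instance from \cite{KKO01} and \cite{BN08}. For arbitrary $X$, homotopy finiteness is announced in \cite{Efi20a}. By \cite{Efi20b} this alone cannot produce a compactification, and to our knowledge the conjecture has remained open for singular $X$.

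A resolution of singularities expresses $\Dcoh{X}$ as a homotopy pushout of simpler categories. The difficulty is that the functors in a pushout diagram need not extend to given compactifications. We deal with it by the method of Imamura~\cite{Ima24}. There, functors are placed inside the derived bicategory $\DBimod$ of dg bimodules, where they acquire right adjoints, and statements about gluings are deduced from a universal property. Accordingly, we extend \emph{bimodules} to the compactifications and glue along the extensions, which are not required to preserve the kernels. The only obstruction is then a class in $K_0$. We show that it can be removed whenever the bimodule has the class of a composite $g_\star\odot f^\star$ of a left adjoint and a right adjoint through a smooth and proper category.

\vspace{1em}\noindent\textbf{Results of this paper.}
An \emph{arrow} $f\colon\cA\to\cB$ is a left adjoint $f_\star\colon\cA\pro\cB$ in $\DBimod$, and $f^\star$ denotes its right adjoint. Let $\fS$ be a class of smooth and proper dg categories which contains $\kk$ and is closed under Morita equivalence and gluing. The main examples are the class of all of them and, for perfect $\kk$, the class $\geo$ of geometric ones. We call $\cA$ \emph{$\fS$-compactifiable} if it has a compactification $\cC/E$ with $\cC\in\fS$. An element of $K_0(\cA^{\mathrm{op}}\otimes\cB)$ is an \emph{$\fS$-class} if it equals $[g_\star\odot f^\star]$ for some arrows $\cA\xleftarrow{f}\cS\xrightarrow{g}\cB$ with $\cS\in\fS$.

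\begin{introthm}[Theorems~\ref{thm:gluing} and \ref{thm:colimits}]\label{A}
The $\fS$-compactifiable dg categories are closed under
\begin{enumerate}
\item gluing along perfect bimodules whose classes are $\fS$-classes;
\item finite homotopy colimits.
\end{enumerate}
\end{introthm}

From this we obtain a necessary and sufficient condition for a positive answer to Kontsevich's question. Write $I_\cA$ for the diagonal bimodule.

\begin{introthm}[Theorem~\ref{thm:criterion}]\label{B}
For a small dg category $\cA$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cA$ is $\fS$-compactifiable.
\item $\cA$ is homotopically finitely presented and $[I_\cA]$ is an $\fS$-class.
\end{enumerate}
\end{introthm}

The closest earlier result, and the model for Theorem~\ref{B}, is Efimov's Wall finiteness obstruction~\cite{Efi23}. It treats the case where $\fS$ consists of the categories with a full exceptional collection. The condition then says that $[I_\cA]$ is a sum of external products, which already fails for perfect complexes on an elliptic curve. The idea of measuring finiteness by $[I_\cA]$ is due to Efimov, and the mapping torus in our proof comes from Mather~\cite{Mat65}. The step that lets us pass to an arbitrary class $\fS$ is Proposition~\ref{prop:enlarge}.

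In Section~\ref{sec:Dmod} we deduce Drinfeld's conjecture from Theorem~\ref{A}, in a stronger form.

\begin{introthm}[Theorem~\ref{thm:drinfeld}]\label{C}
Let $X$ be a separated scheme of finite type over a field of characteristic zero. There are a smooth projective variety $V$ and an object $E\in D^b(\coh V)$ such that $\Dcoh{X}$ is Morita equivalent to $D^b(\coh V)/E$.
\end{introthm}

Orlov~\cite{Orl16} raised the question of which smooth and proper dg categories are \emph{geometric}, that is, admissible in the derived category of a smooth projective variety. Positive results include gluings of geometric categories~\cite{Orl16} and smooth proper Deligne--Mumford stacks in characteristic zero~\cite{BLS16}. Theorem~\ref{B} shows that the answer depends only on the motive.

\begin{introcor}[Corollary~\ref{cor:motive} and Theorem~\ref{thm:orders}]\label{D}\leavevmode
\begin{enumerate}
\item Over a perfect field, a smooth and proper dg category is geometric if and only if its $K_0$-motive is a direct summand of that of a smooth projective variety.
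\item In characteristic zero, $D^b(\coh\Lambda)$ is geometric for every coherent algebra $\Lambda$ on a projective scheme which locally has finite global dimension.
\end{enumerate}
\end{introcor}

\vspace{1em}\noindent\textbf{Outline.}
Sections~\ref{sec:tri} and \ref{sec:dg} state the known results that we use. Section~\ref{sec:collage} expresses several colimits of dg categories as quotients of gluings. Section~\ref{sec:main} contains the proofs of Theorems~\ref{A} and \ref{B}. The applications are in Sections~\ref{sec:Dmod} and \ref{sec:geo}. Appendix~\ref{sec:app} reviews $\cD$-modules on singular schemes.

\section{Preliminaries on triangulated categories}\label{sec:tri}

For a set $\mathsf E$ of objects in a triangulated category $\cT$ with coproducts, $\Loc(\mathsf E)$ denotes the localizing subcategory it generates. We write $\cT^{\mathrm{cpt}}$ for the compact objects. A \emph{generator} of a small triangulated category is an object contained in no proper thick subcategory.

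\begin{proposition}[{\cite[Theorem 2.1]{Nee92}, \cite[Theorem 2.1]{Tho97}}]\label{prop:NT}
Let $\cT$ be compactly generated, let $\mathsf E\subseteq\cT^{\mathrm{cpt}}$ be a set, and put $\cT'=\cT/\Loc(\mathsf E)$.
\begin{enumerate}
\item The Verdier quotient of $\cT^{\mathrm{cpt}}$ by the thick closure of $\mathsf E$ embeds fully faithfully in $\cT'^{\,\mathrm{cpt}}$. Every object of $\cT'^{\,\mathrm{cpt}}$ is a summand of an object in the image.
\item An object of $\cT'^{\,\mathrm{cpt}}$ lies in the essential image if and only if its class lies in the image of $K_0(\cT^{\mathrm{cpt}})\to K_0(\cT'^{\,\mathrm{cpt}})$.
\end{enumerate}
\end{proposition}

In particular, $M\oplus M[1]$ lies in the essential image for every compact $M\in\cT'$.

\begin{lemma}\label{lem:window}
Let $\cW,\cN_-,\cN_+$ be triangulated subcategories of a triangulated category $\cP$. Suppose that there are no nonzero morphisms from $\cN_-$ to $\cW$, from $\cN_-$ to $\cN_+$, or from $\cW$ to $\cN_+$. Then $\cW\to\cP/\langle\cN_-,\cN_+\rangle$ is fully faithful.
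\end{lemma}

\begin{proof}
Passing to $\cP/\cN_-$ does not change morphisms into objects of $\cW$ or of $\cN_+$. Thus $\cW$ embeds in $\cP/\cN_-$ and is left orthogonal there to the image of $\cN_+$. Dividing further by that image does not change morphisms out of objects of $\cW$.
\end{proof}

\section{Dg bimodules and Morita theory}\label{sec:dg}

All dg categories in this section are small and $\kk$-linear. We write $\Perf(\cA)$ for the dg category of compact objects of $D(\cA)$.

\subsection{Arrows and their adjoints}

We use the conventions of \cite{Ima24}. A bimodule $\varphi\colon\cA\pro\cB$ is a right module over $\cA^{\mathrm{op}}\otimes\cB$, with values $\varphi(B,A)$. The Hom category $D(\cA,\cB)$ of $\DBimod$ is the derived category of such bimodules. Composition is $\psi\odot\varphi=\varphi\otimes^{\mathbb L}_\cB\psi$, with identities $I_\cA$.

We call $\varphi$ \emph{perfect} if it is compact in $D(\cA,\cB)$. It is \emph{right compact} if every $\varphi(-,A)$ is compact in $D(\cB)$, and \emph{left compact} if every $\varphi(B,-)$ is compact in $D(\cA^{\mathrm{op}})$.

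\begin{proposition}[{\cite[Theorem A and \S4]{Ima24}}]\label{prop:adjoint}
The left adjoints in $\DBimod$ are exactly the right compact bimodules. The right adjoints are exactly the left compact bimodules.
\end{proposition}

We call a right compact bimodule an \emph{arrow} $f\colon\cA\to\cB$, and write $f_\star\dashv f^\star$ for the adjunction. Arrows are the same as quasi-functors $\cA\to\Perf(\cB)$. By Proposition~\ref{prop:adjoint}, their inclusion in $\DBimod$ is a proarrow equipment. For arrows $f\colon\cA\to\cA'$ and $g\colon\cB\to\cB'$, define
\[
(f,g)_!\colon D(\cA,\cB)\to D(\cA',\cB'),\qquad \varphi\mapsto g_\star\odot\varphi\odot f^\star .
\]
For dg functors, this is extension of scalars along $f^{\mathrm{op}}\otimes g$. It is left adjoint to $\psi\mapsto g^\star\odot\psi\odot f_\star$, which preserves coproducts. Hence $(f,g)_!$ preserves perfect bimodules. Morphisms that correspond under such adjunctions are called \emph{mates}.

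Let $\Mor$ be the $\infty$-category of dg categories localized at the Morita equivalences~\cite{Tab05}. By \cite{Toe07}, the mapping space $\Map(\cA,\cT)$ is the space of arrows $\cA\to\cT$, that is, the maximal subgroupoid of the $\infty$-category of right compact bimodules. Colimits of dg categories are always taken in $\Mor$, and $\simeq$ between dg categories means equivalence in $\Mor$. The coproduct $\cA\sqcup\cB$ is the disjoint union.

We also write $\Map$ for mapping spaces of bimodules. Given arrows $\cA\to\cB$ and $F\colon\cA\to\cT$, we write $\Map_\cA(\cB,\cT)$ for the fibre of $\Map(\cB,\cT)\to\Map(\cA,\cT)$ over $F$.

\subsection{Finiteness conditions}

A dg category $\cA$ is \emph{smooth} if $I_\cA$ is perfect. It is \emph{proper} if its Hom complexes have finite-dimensional total cohomology. It is a \emph{finite cell} category if it is obtained from $\kk\sqcup\dots\sqcup\kk$ by freely adjoining finitely many morphisms, each with differential in the category generated by the earlier ones. It is \emph{homotopically finitely presented} if it is a retract in $\Mor$ of a finite cell category.

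\begin{proposition}[{\cite[\S2]{TV07}, \cite[\S2]{Efi20a}}]\label{prop:finite}\leavevmode
\begin{enumerate}
\item If $\cA$ is smooth, then $\Perf(\cA)$ has a generator. Moreover, every $\cA$-module whose values have finite-dimensional total cohomology is perfect.
\item Smooth and proper dg categories, and their quotients by a single object, are homotopically finitely presented.
\item Homotopically finitely presented dg categories are smooth.
\end{enumerate}
\end{proposition}

A perfect bimodule $\cA\pro\cB$ is right compact if $\cA$ is proper, and left compact if $\cB$ is proper. Both statements can be checked on representable bimodules.

\subsection{Quotients}

For a set $\mathsf E$ of objects of $\Perf(\cC)$, let $q\colon\cC\to\cC/\mathsf E$ be the arrow to the dg quotient of $\Perf(\cC)$ by $\mathsf E$. We recall the following from \cite{Dri04} and \cite{Tab10}.
\begin{itemize}
\item $\Map(\cC/\mathsf E,\cT)$ is the union of the components of $\Map(\cC,\cT)$ consisting of the arrows that annihilate $\mathsf E$.
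\item $D(\cC/\mathsf E)=D(\cC)/\Loc(\mathsf E)$.
\item Opposites and tensor products of quotients are quotients.
\end{itemize}
We call $q$ a \emph{finite quotient} if $\mathsf E$ can be taken to be one object.

\begin{lemma}\label{lem:quotient}\leavevmode
\begin{enumerate}
\item For a quotient $q\colon\cC\to\cA$, the counit $(q,q)_!I_\cC\to I_\cA$ is invertible.
\item Finite quotients are closed under composition and cobase change.
\item Let $q_i\colon\cC_i\to\cA_i$ be quotients for $i=1,2$, and let $\varphi\colon\cA_1\pro\cA_2$ be perfect. If $[\varphi]$ lies in the image of $(q_1,q_2)_!$ on $K_0$, then $\varphi\cong(q_1,q_2)_!\widetilde\varphi$ for a perfect bimodule $\widetilde\varphi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) This says that restriction $D(\cA)\to D(\cC)$ is fully faithful, and restriction is right adjoint to a Verdier quotient.

(2) Stability under cobase change follows from the universal property. Let $E'\in\Perf(\cC/E)$. By Proposition~\ref{prop:NT} we can lift $E'\oplus E'[1]$ to an object $E''\in\Perf(\cC)$. Then $(\cC/E)/E'\simeq\cC/(E\oplus E'')$.

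(3) Apply Proposition~\ref{prop:NT}~(2) to the quotient $q_1^{\mathrm{op}}\otimes q_2$.
\end{proof}

An arrow with invertible counit need not be a quotient, even when its source is smooth and proper; see \cite[Theorem 1.3]{Fro26}. For this reason we will exhibit all our compactifications directly as composites of finite quotients.

\section{Collages and cell attachments}\label{sec:collage}

\subsection{Collages}

The \emph{collage} $\Coll(\varphi)$ of a bimodule $\varphi\colon\cA\pro\cB$ is the following dg category. It contains $\cA$ and $\cB$ as disjoint full subcategories and has no other objects. The complex of morphisms from $B\in\cB$ to $A\in\cA$ is $\varphi(B,A)$, and the one from $A$ to $B$ is zero. Up to Morita equivalence, this is the gluing of \cite[\S4]{KL15}. Every pretriangulated dg category with a two-term semiorthogonal decomposition is Morita equivalent to a collage of its components.

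The next statement is the counterpart, for arrows out of a gluing, of the universal property used in \cite[\S6.3]{Ima24}.

\begin{proposition}\label{prop:collage}
Let $\varphi\colon\cA\pro\cB$ be a bimodule.
\begin{enumerate}
\item The fibre of $\Map(\Coll(\varphi),\cT)\to\Map(\cA,\cT)\times\Map(\cB,\cT)$ over $(F,G)$ is naturally
\[
\Map(\varphi,G^\star\odot F_\star)\simeq\Map(G_\star\odot\varphi,F_\star).
\]
\item For arrows $f\colon\cA\to\cA'$ and $g\colon\cB\to\cB'$, we have
\[
\Coll\bigl((f,g)_!\varphi\bigr)\simeq\Coll(\varphi)\sqcup_{\cA\sqcup\cB}(\cA'\sqcup\cB').
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(1) We may assume that $\cA$ and $\cB$ are cofibrant and that $\cT$ is Morita fibrant. Then $F$ and $G$ are represented by dg functors. The functor $\Coll$ from bimodules to dg categories under $\cA\sqcup\cB$ is left adjoint to $(F,G)\mapsto\cT(G-,F-)$. Fibrations of dg categories are surjective on Hom complexes, and trivial fibrations induce surjective quasi-isomorphisms on them. Hence this is a Quillen adjunction for the projective model structure on bimodules. The derived adjunction gives the claim, because $\cT(G-,F-)\cong G^\star\odot F_\star$.

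(2) Fix arrows $F\colon\cA'\to\cT$ and $G\colon\cB'\to\cT$. By (1), their extensions to the two sides form the spaces
\[
\Map\bigl((f,g)_!\varphi,\,G^\star\odot F_\star\bigr)\quad\text{and}\quad\Map\bigl(\varphi,\,(Gg)^\star\odot(Ff)_\star\bigr).
\]
Taking mates identifies these spaces naturally in $(\cT,F,G)$.
\end{proof}

\subsection{Inverting and killing $2$-cells}

Let $\beta$ be a $2$-cell between two arrows $\cA\to\cB$, and suppose that $\Perf(\cA)$ has a generator $A_0$. Put
\[
\cB[\beta^{-1}]=\cB/\Cone(\beta_{A_0}).
\]
This is a finite quotient of $\cB$. Arrows out of it are the arrows $H\colon\cB\to\cT$ for which $H\beta$ is invertible, since invertibility can be tested on $A_0$.

\begin{lemma}\label{lem:coeq}
Let $f,g\colon\cA\to\cB$ be arrows, where $\Perf(\cA)$ has a generator. The coequalizer of $f$ and $g$ is a finite quotient of $\Coll(f_\star\oplus g_\star)$.
\end{lemma}

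\begin{proof}
By Proposition~\ref{prop:collage}, an arrow out of the collage consists of arrows $F\colon\cA\to\cT$ and $G\colon\cB\to\cT$ with $2$-cells $Gf\Rightarrow F\Leftarrow Gg$. Invert the two universal $2$-cells. For fixed $G$, the space of arrows $F$ with an equivalence $Gg\simeq F$ is contractible. The quotient therefore classifies arrows $G$ with an equivalence $Gf\simeq Gg$.
\end{proof}

\begin{definition}
Suppose that $\Perf(\cB)$ has a generator. Let $p\colon P\to I_\cB$ be a morphism of bimodules, with cofibre $u\colon I_\cB\to Q$. Let $F,G\colon\cB\to\Coll(Q)$ and $\alpha\colon G_\star\odot Q\to F_\star$ be the universal data. Put $\beta=\alpha\circ(G_\star\odot u)$ and
\[
\cB\cell p=\Coll(Q)[\beta^{-1}].
\]
We regard it as a dg category under $\cB$ by means of $G$.
\end{definition}

\begin{lemma}\label{lem:cell}
For an arrow $H\colon\cB\to\cT$, the space $\Map_\cB(\cB\cell p,\cT)$ is naturally the space of null-homotopies of $H_\star\odot p$.
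\end{lemma}

\begin{proof}
By Proposition~\ref{prop:collage}, it is the space of arrows $F$ with a morphism $H_\star\odot Q\to F_\star$ whose composite with $H_\star\odot u$ is invertible. This is the space of retractions of $H_\star\odot u$. Since $H_\star\odot Q$ is the cofibre of $H_\star\odot p$, a retraction is the same as a null-homotopy of $H_\star\odot p$.
\end{proof}

We will twice use this construction to remove a freely adjoined $2$-cell. Let $j\colon\cA\to\cB$ be an arrow, let $P\in D(\cA,\cA)$, and let $\theta\colon j_\star\odot P\to j_\star$ be a morphism with mate $p\colon(j,j)_!P\to I_\cB$.

\begin{lemma}\label{lem:cancel}
Suppose that $\Perf(\cB)$ has a generator. Suppose also that for every arrow $F\colon\cA\to\cT$, the map
\[
\Map_\cA(\cB,\cT)\to\Map(F_\star\odot P,F_\star),\qquad H\mapsto H_\star\odot\theta,
\]
is an equivalence onto a union of components that contains $0$. Then $\cA\to\cB\to\cB\cell p$ is an equivalence.
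\end{lemma}

\begin{proof}
The morphisms $H_\star\odot p$ and $H_\star\odot\theta$ are mates. By Lemma~\ref{lem:cell}, $\Map_\cA(\cB\cell p,\cT)$ is therefore the fibre of the displayed map over $0$, which is contractible. Thus $\cB\cell p$ is initial among dg categories under $\cA$.
\end{proof}

\section{Existence of smooth compactifications}\label{sec:main}

\subsection{Gluing classes}

\begin{definition}
A \emph{gluing class} is a class $\fS$ of smooth and proper dg categories which contains $\kk$ and is closed under Morita equivalences and under collages of perfect bimodules. An \emph{$\fS$-compactification} of $\cA$ is a finite quotient $q\colon\cC\to\cA$ with $\cC\in\fS$.
\end{definition}

\begin{example}\label{ex:classes}\leavevmode
\begin{enumerate}
\item All smooth and proper dg categories form a gluing class, since the collage of a perfect bimodule between smooth dg categories is smooth (\cite[Theorem 3.24]{LS14}). This class gives the usual smooth categorical compactifications.
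\item Let $\kk$ be perfect. Let $\geo$ consist of the \emph{geometric} dg categories, namely those Morita equivalent to an admissible subcategory of $\Perf(V)$ for a smooth projective variety $V$. By \cite[Theorem 4.15]{Orl16}, a proper dg category glued from geometric ones is geometric. So $\geo$ is a gluing class.

An admissible subcategory of $\Perf(V)$ is the quotient of $\Perf(V)$ by its orthogonal, and the orthogonal has a generator. By Lemma~\ref{lem:quotient}~(2), every $\geo$-compactifiable category is thus a finite quotient of some $\Perf(V)$.
\end{enumerate}
\end{example}

For the rest of this section we fix a gluing class $\fS$.

\begin{definition}
An \emph{$\fS$-class} in $K_0(\cA^{\mathrm{op}}\otimes\cB)$ is an element of the form
\[
[g_\star\odot f^\star]=(f,g)_![I_\cS],
\]
where $\cS\in\fS$ and $f\colon\cS\to\cA$, $g\colon\cS\to\cB$ are arrows.
\end{definition}

\begin{lemma}\label{lem:classes}\leavevmode
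\begin{enumerate}
\item The $\fS$-classes form a subgroup, and every $(f,g)_!$ preserves them.
\item If $\cA$ is $\fS$-compactifiable, then $I_\cA$ is perfect and $[I_\cA]$ is an $\fS$-class. The same holds for $h_\star$, for every arrow $h\colon\cA\to\cB$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Sums are realized on $\cS\sqcup\cS'=\Coll(0)$, and negatives by replacing $g$ with $g[1]$. The second claim follows by composing arrows.

(2) Use Lemma~\ref{lem:quotient}~(1) and the formula $h_\star=(\mathrm{id},h)_!I_\cA$.
\end{proof}

We first treat bimodules whose classes already lift to given compactifications.

\begin{lemma}\label{lem:lifted}\leavevmode
\begin{enumerate}
\item Let $q_i\colon\cC_i\to\cA_i$ be $\fS$-compactifications for $i=1,2$. Let $\varphi\colon\cA_1\pro\cA_2$ be perfect, with class in the image of $(q_1,q_2)_!$. Then $\Coll(\varphi)$ has an $\fS$-compactification through which both arrows $\cC_i\to\Coll(\varphi)$ factor.
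\item Let $q\colon\cC\to\cB$ be an $\fS$-compactification. Let $p\colon P\to I_\cB$ be a morphism, where $P$ is perfect with class in the image of $(q,q)_!$. Then $\cB\cell p$ has an $\fS$-compactification through which $\cC\to\cB\cell p$ factors.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma~\ref{lem:quotient}~(3), we have $\varphi\cong(q_1,q_2)_!\widetilde\varphi$ with $\widetilde\varphi$ perfect. Then $\Coll(\widetilde\varphi)\in\fS$. By Proposition~\ref{prop:collage}~(2), the arrow $\Coll(\widetilde\varphi)\to\Coll(\varphi)$ is a cobase change of the finite quotient $q_1\sqcup q_2$.

(2) Let $Q$ be the cofibre of $p$. By Lemma~\ref{lem:quotient}~(1), $Q$ is perfect and $[Q]=[I_\cB]-[P]$ lies in the image of $(q,q)_!$. Apply (1) to $Q$, and compose with the finite quotient $\Coll(Q)\to\cB\cell p$.
\end{proof}

\subsection{Enlarging a compactification}

An arrow $f$ from a smooth and proper category need not lift to a given compactification, but $f\oplus f[1]$ always does. Gluing along this sum adjoins the lift that we want, together with one superfluous $2$-cell. Once $f$ has been lifted, that $2$-cell can be killed.

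\begin{proposition}\label{prop:enlarge}
Let $\cA$ be $\fS$-compactifiable, and let $f\colon\cS\to\cA$ be an arrow with $\cS\in\fS$. Then $\cA$ has an $\fS$-compactification through which $f$ factors.
\end{proposition}

\begin{proof}
The bimodule $\varphi=f_\star\oplus f_\star[1]\colon\cS\pro\cA$ is perfect and has class zero. Apply Lemma~\ref{lem:lifted}~(1) to the identity of $\cS$ and any $\fS$-compactification of $\cA$. We obtain an $\fS$-compactification $\cC\to\Coll(\varphi)$ through which $\cS\to\Coll(\varphi)$ factors.

An arrow $\Coll(\varphi)\to\cT$ consists of arrows $F\colon\cS\to\cT$ and $G\colon\cA\to\cT$ with $2$-cells
\[
\alpha_0\colon Gf\Rightarrow F,\qquad\alpha_1\colon Gf[1]\Rightarrow F.
\]
Let $\cB$ be obtained from $\Coll(\varphi)$ by inverting the universal $\alpha_0$, and let $j\colon\cA\to\cB$ be the canonical arrow. The composite $q\colon\cC\to\cB$ is an $\fS$-compactification. Since $\alpha_0$ is invertible in $\cB$, there is an arrow $s\colon\cS\to\cC$ with $qs\cong jf$.

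Put $P=(f_\star\odot f^\star)[1]$. For every $G\colon\cA\to\cT$, the assignment $(F,\alpha_0,\alpha_1)\mapsto\alpha_0^{-1}\alpha_1$ and the passage to mates give natural equivalences
\[
\Map_\cA(\cB,\cT)\simeq\Map(G_\star\odot f_\star[1],\,G_\star\odot f_\star)\simeq\Map(G_\star\odot P,\,G_\star).
\]
Let $\theta\colon j_\star\odot P\to j_\star$ correspond to the identity of $\cB$, and let $p\colon(j,j)_!P\to I_\cB$ be its mate. By Lemma~\ref{lem:cancel}, the composite $\cA\to\cB\to\cB\cell p$ is an equivalence.

On the other hand, the source of $p$ lifts along $q$:
\[
(j,j)_!P\cong(jf,jf)_!I_\cS[1]\cong(q,q)_!\bigl((s,s)_!I_\cS[1]\bigr).
\]
Lemma~\ref{lem:lifted}~(2) therefore gives an $\fS$-compactification of $\cB\cell p\simeq\cA$ through which $\cC\to\cB\cell p$ factors. The composite $\cS\xrightarrow{s}\cC\to\cB\cell p\simeq\cA$ is isomorphic to $f$, so $f$ factors through it too.
\end{proof}

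\subsection{Gluings and finite colimits}

\begin{theorem}\label{thm:gluing}
Let $\cA$ and $\cB$ be $\fS$-compactifiable.
\begin{enumerate}
\item If $\varphi\colon\cA\pro\cB$ is perfect and $[\varphi]$ is an $\fS$-class, then $\Coll(\varphi)$ is $\fS$-compactifiable.
\item If $P\colon\cB\pro\cB$ is perfect and $[P]$ is an $\fS$-class, then $\cB\cell p$ is $\fS$-compactifiable for every $p\colon P\to I_\cB$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Write $[\varphi]=(f,g)_![I_\cS]$. By Proposition~\ref{prop:enlarge}, there are $\fS$-compactifications $q_1$ of $\cA$ and $q_2$ of $\cB$ with $f\cong q_1\widetilde f$ and $g\cong q_2\widetilde g$. Then $[\varphi]=(q_1,q_2)_!(\widetilde f,\widetilde g)_![I_\cS]$, and Lemma~\ref{lem:lifted}~(1) applies.

(2) By Lemma~\ref{lem:classes}, the cofibre $Q$ of $p$ is perfect and $[Q]$ is an $\fS$-class. Now apply (1), and recall that $\cB\cell p$ is a finite quotient of $\Coll(Q)$.
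\end{proof}

\begin{theorem}\label{thm:colimits}
The $\fS$-compactifiable dg categories are closed under finite colimits in $\Mor$.
\end{theorem}

\begin{proof}
The initial object is the quotient of $\kk$ by its generator. Binary coproducts are collages of the zero bimodule, so Theorem~\ref{thm:gluing}~(1) covers them.

Let $f,g\colon\cA\to\cB$ be arrows between $\fS$-compactifiable categories. By Lemma~\ref{lem:classes}, $f_\star\oplus g_\star$ is perfect and its class is an $\fS$-class. The coequalizer of $f$ and $g$ is then $\fS$-compactifiable by Theorem~\ref{thm:gluing}~(1) and Lemma~\ref{lem:coeq}.

A pushout $\cB_1\sqcup_\cA\cB_2$ is the coequalizer of two arrows $\cA\to\cB_1\sqcup\cB_2$. All finite colimits are built from pushouts and the initial object.
\end{proof}

\subsection{The class of the diagonal}

\begin{theorem}\label{thm:criterion}
For a small dg category $\cA$, the following are equivalent.
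\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cA$ is $\fS$-compactifiable.
\item $\cA$ is homotopically finitely presented and $[I_\cA]$ is an $\fS$-class.
\end{enumerate}
\end{theorem}

\begin{proof}
(i) $\Rightarrow$ (ii): Combine Proposition~\ref{prop:finite}~(2) and Lemma~\ref{lem:classes}~(2).

(ii) $\Rightarrow$ (i): Choose a finite cell category $\cA'$ and arrows $i\colon\cA\to\cA'$, $r\colon\cA'\to\cA$ with $ri\cong\mathrm{id}$. Adjoining a morphism with prescribed differential is a homotopy pushout along an arrow $\Coll(\kk[m])\to\Coll(0)$, where $\kk[m]$ and $0$ are bimodules $\kk\pro\kk$. Both collages lie in $\fS$. So $\cA'$ is $\fS$-compactifiable by Theorem~\ref{thm:colimits}. By the same theorem, so is the coequalizer $\cB$ of $ir$ and $\mathrm{id}_{\cA'}$.

Consider the space of pairs of arrows $F\colon\cA\to\cT$, $G\colon\cA'\to\cT$ equipped with equivalences $Gi\simeq F$ and $Fr\simeq G$. Eliminating $F$ by means of the first equivalence identifies it with $\Map(\cB,\cT)$. Eliminating $G$ by means of the second identifies it with the space of arrows $F$ with an equivalence $Fri\simeq F$. Since $ri\cong\mathrm{id}$, we conclude that $\cB$ classifies arrows out of $\cA$ together with an automorphism.

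Let $j\colon\cA\to\cB$ and $t\colon j\Rightarrow j$ be the universal such pair. Take $P=I_\cA$ and $\theta=t-\mathrm{id}$ in Lemma~\ref{lem:cancel}. The map considered there is the inclusion of the automorphisms of $F$ into $\Map(F_\star,F_\star)$, followed by subtraction of the identity. It is an equivalence onto a union of components containing $0$. Hence $\cA\simeq\cB\cell p$ for a morphism $p\colon(j,j)_!I_\cA\to I_\cB$.

The source of $p$ is perfect, because $\cA$ is smooth. Its class is an $\fS$-class, because $[I_\cA]$ is. Theorem~\ref{thm:gluing}~(2) completes the proof.
\end{proof}

\section{Application to $\cD$-modules}\label{sec:Dmod}

In this section $\kk$ has characteristic zero. Our conventions on $\cD$-modules are in Appendix~\ref{sec:app}.

\subsection{Smooth projective varieties}

Let $Y$ be a connected smooth projective variety of dimension $n$. Let $\cR=\bigoplus_{m\ge0}\cD_Y^{\le m}t^m$ be the Rees algebra of the order filtration. The element $t$ is central and regular, and $\overline\cR=\cR/t\cR$ is $\operatorname{Sym}T_Y$. The argument below is the usual one for graded Gorenstein algebras (compare \cite{KKO01}, \cite{Orl09}). We give it in full because we need a generator of the kernel.

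We work in the derived category of quasi-coherent graded right $\cR$-modules, with $M(m)_j=M_{m+j}$. For $F\in\Perf(Y)$, put
\[
P_m(F)=F\otimes_{\cO_Y}\cR(m),\qquad\overline P_m(F)=F\otimes_{\cO_Y}\overline\cR(m).
\]
Let $N_m(F)$ be $F$ placed in internal degree $-m$, with $\cR_{>0}$ acting by zero. We have
\begin{equation}\label{eq:adj}
\RHom(P_m(F),M)=\RHom_Y(F,M_{-m}),
\end{equation}
so the $P_m(F)$ are compact generators. There are triangles
\begin{equation}\label{eq:t}
P_{m-1}(F)\xrightarrow{\ t\ }P_m(F)\to\overline P_m(F),
\end{equation}
and, for bounded complexes $F$ of vector bundles, Koszul resolutions
\begin{equation}\label{eq:koszul}
0\to\overline P_{m-n}\bigl(F\otimes{\textstyle\bigwedge^n}T_Y\bigr)\to\dots\to\overline P_{m-1}(F\otimes T_Y)\to\overline P_m(F)\to N_m(F)\to0.
\end{equation}
Let $\cP$ be the dg category of compact objects. Let $\cK$ and $\cN$ be the thick subcategories generated by all $\overline P_m(F)$ and by all $N_m(F)$, respectively. Then $\cN\subseteq\cK\subseteq\cP$.

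\begin{lemma}\label{lem:rees}
We have $\cP/\cK\simeq\Dcoh{Y}$.
\end{lemma}

\begin{proof}
By \eqref{eq:adj} and \eqref{eq:t}, a complex $M$ is right orthogonal to $\cK$ if and only if $t\colon M_j\to M_{j+1}$ is a quasi-isomorphism for all $j$. Such complexes form the derived category of graded modules over the central localization $\cR[t^{-1}]=\cD_Y[t^{\pm1}]$, which is $\DMod(Y)$. Thus $M\mapsto M[t^{-1}]_0$ identifies the quotient by $\Loc(\cK)$ with $\DMod(Y)$. Now pass to compact objects.
\end{proof}

\begin{proposition}\label{prop:smooth}
The dg category $\Dcoh{Y}$ is $\geo$-compactifiable.
\end{proposition}

\begin{proof}
Let $\cW\subseteq\cP$ be the thick subcategory generated by the $P_m(F)$ with $0\le m\le n$. By \eqref{eq:adj},
\[
\RHom(P_a(F),P_b(F'))=\RHom_Y\bigl(F,F'\otimes_{\cO_Y}\cD_Y^{\le b-a}\bigr).
\]
Hence $\cW$ is proper and has a semiorthogonal decomposition into $n+1$ copies of $\Perf(Y)$. In particular $\cW\in\geo$.

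We claim that $\cW\to\cP/\cN$ is fully faithful. Let $\cN_-$ and $\cN_+$ be generated by the $N_m(F)$ with $m\le n$ and with $m>n$, respectively. By \eqref{eq:adj}, $\RHom(P_a(F),N_m(F'))=0$ unless $a=m$. Both $\cW$ and $\cN_-$ lie in the thick subcategory generated by the $P_a(F)$ with $a\le n$; for $\cN_-$ this follows from \eqref{eq:t} and \eqref{eq:koszul}. So neither has nonzero morphisms to $\cN_+$.

Since $t$ is regular, we have
\[
\RHom_\cR(N_m(F),P_b(F'))\cong\RHom_{\overline\cR}(N_m(F),\overline P_{b+1}(F'))[-1].
\]
By \eqref{eq:koszul}, the right-hand side is $\RHom_Y(F,F'\otimes C)[-1]$, where $C$ is the Koszul complex
\[
\operatorname{Sym}^lT_Y\to\Omega^1_Y\otimes\operatorname{Sym}^{l+1}T_Y\to\dots\to\Omega^n_Y\otimes\operatorname{Sym}^{l+n}T_Y,\qquad l=b+1-m.
\]
This complex is exact unless $l=-n$, that is, unless $m=b+n+1$. So there are no nonzero morphisms from $\cN_-$ to $\cW$. The claim follows from Lemma~\ref{lem:window}.

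Let $G$ be a generator of $\Perf(Y)$, and put $E=\bigoplus_{m=1}^n\overline P_m(G)$. By \eqref{eq:t}, $E$ lies in $\cW$. In $\cP/\cN$ the last term of \eqref{eq:koszul} vanishes. As $\bigwedge^nT_Y$ is invertible, ascending and descending induction on $m$ show that every $\overline P_m(F)$ lies in the thick closure of $E$ in $\cP/\cN$. By \eqref{eq:t}, every $P_m(F)$ then lies in the thick closure of the image of $\cW$.

It follows that $\cW\simeq\cP/\cN$ and $\cW/E\simeq\cP/\cK$. We conclude by Lemma~\ref{lem:rees}.
\end{proof}

\subsection{Separated schemes of finite type}

\begin{theorem}\label{thm:drinfeld}
Let $X$ be a separated scheme of finite type over $\kk$. There are a smooth projective variety $V$ and an object $E\in D^b(\coh V)$ with $\Dcoh{X}\simeq D^b(\coh V)/E$.
\end{theorem}

\begin{proof}
By Example~\ref{ex:classes}~(2), it is enough to show that $\Dcoh{X}$ is $\geo$-compactifiable.

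Suppose first that $X$ is proper. We argue by induction on $\dim X$, starting from the empty scheme. We may assume that $X$ is reduced. Apply Chow's lemma and resolution of singularities to each irreducible component. This gives a proper morphism $\pi\colon Y\to X$ from a disjoint union of smooth projective varieties, and a dense open subset $U\subseteq X$ such that $\pi^{-1}(U)$ is dense in $Y$ and maps isomorphically onto $U$.

Put $Z=X\setminus U$ and $Z'=\pi^{-1}(Z)$. Both are proper and have dimension less than $\dim X$. By Proposition~\ref{prop:descent},
\[
\Dcoh{X}\simeq\Dcoh{Y}\sqcup_{\Dcoh{Z'}}\Dcoh{Z}.
\]
The categories for $Z$ and $Z'$ are $\geo$-compactifiable by induction. The category for $Y$ is a finite coproduct of categories treated in Proposition~\ref{prop:smooth}. Theorem~\ref{thm:colimits} gives the result for $X$.

In general, Nagata's theorem embeds $X$ as an open subscheme of a proper scheme $\overline X$. Let $Z$ be the complement. By Proposition~\ref{prop:Dfacts}, $\Dcoh{X}$ is the quotient of $\Dcoh{\overline X}$ by $\Dcoh{Z}$. The latter is $\geo$-compactifiable by the proper case, so it has a generator. Hence $\Dcoh{X}$ is a finite quotient of $\Dcoh{\overline X}$, and Lemma~\ref{lem:quotient}~(2) applies.
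\end{proof}

\section{Application to geometric dg categories}\label{sec:geo}

In this section $\kk$ is perfect. The category of \emph{$K_0$-motives} has the smooth and proper dg categories as objects. Its Hom groups are $K_0(\cA^{\mathrm{op}}\otimes\cB)$, and composition is induced by $\odot$. Perfect bimodules between such categories are both left and right compact. By Proposition~\ref{prop:adjoint}, each of them can be written both as $g_\star$ and as $f^\star$.

\begin{corollary}\label{cor:motive}
For a smooth and proper dg category $\cA$, the following are equivalent.
\begin{enumerate}[label=\textup{(\roman*)}]
\item $\cA$ is geometric.
\item The $K_0$-motive of $\cA$ is a retract of that of $\Perf(V)$ for a smooth projective variety $V$.
\item $[I_\cA]$ is a $\geo$-class.
\end{enumerate}
\end{corollary}

\begin{proof}
(i) $\Rightarrow$ (ii): Use the inclusion into $\Perf(V)$ and its adjoint.

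(ii) $\Rightarrow$ (iii): We have $[I_\cA]=[\psi\odot\varphi]$ for perfect bimodules $\varphi\colon\cA\pro\Perf(V)$ and $\psi\colon\Perf(V)\pro\cA$. Write $\varphi=f^\star$ and $\psi=g_\star$.

(iii) $\Rightarrow$ (i): By Proposition~\ref{prop:finite}~(2), Theorem~\ref{thm:criterion} and Example~\ref{ex:classes}~(2), there is a finite quotient $q\colon\Perf(V)\to\cA$. The bimodule $q^\star=(q,\mathrm{id})_!I_{\Perf(V)}$ is perfect. It is right compact since $\cA$ is proper, so it defines an arrow $\cA\to\Perf(V)$. This arrow is fully faithful by Lemma~\ref{lem:quotient}~(1). Its left and right adjoints are perfect, hence are arrows, and so its image is admissible.
\end{proof}

Condition (iii) can be checked by d\'evissage.

\begin{theorem}\label{thm:orders}
Let $X$ be a projective scheme over a field of characteristic zero. Let $\Lambda$ be a coherent $\cO_X$-algebra whose rings of sections over some affine open cover have finite global dimension. Then $\cA=D^b(\coh\Lambda)$ is geometric.
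\end{theorem}

\begin{proof}
By the hypothesis, $\cA$ is generated by $G\otimes\Lambda$ for a generator $G$ of $\Perf(X)$. Thus it is proper. It is smooth by \cite{ELS20}, where smoothness of $D^b(\coh\Lambda)$ is proved for every coherent algebra on a separated scheme of finite type over a perfect field.

The K\"unneth formula for generators identifies $D(\cA,\cA)$ with the derived category of quasi-coherent $\Lambda^{\mathrm{op}}\boxtimes\Lambda$-modules on $X\times X$. By Proposition~\ref{prop:finite}~(1), the perfect bimodules are the bounded coherent complexes. In the same way, for smooth projective $Y$, the perfect bimodules $\cA\pro\Perf(Y)$ are the bounded coherent complexes of $\Lambda^{\mathrm{op}}\boxtimes\cO_Y$-modules.

By Corollary~\ref{cor:motive}, it suffices to prove that $[M]$ is a $\geo$-class for every coherent $\Lambda^{\mathrm{op}}\boxtimes\Lambda$-module $M$. We use noetherian induction on the image $Z\subseteq X$ of its support under the second projection. Filtering $M$ by products of two-sided ideals of the second factor $\Lambda$, we reduce to the following situation:
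\begin{itemize}
\item $Z$ is integral with generic point $\eta$, and $M$ is a sheaf on $X\times Z$;
\item the second factor acts on $M_\eta=M|_{X\times\eta}$ through a simple quotient $B$ of $\Lambda\otimes\kappa(\eta)$.
\end{itemize}

Let $Y_\eta$ be the Severi--Brauer variety of $B$ over its centre. It carries a vector bundle $\cE_\eta$ with a right action of $B$ such that $R\Gamma(\cE_\eta^\vee\otimes\cE_\eta)\cong B$ as a $B$-bimodule (\cite[\S8.4]{Qui73}). Spreading out and resolving singularities, we realize $Y_\eta$ as the generic fibre of a morphism $\pi\colon Y\to Z$ with $Y$ smooth and projective. Extend $\cE_\eta$ to a coherent $\pi^*(\Lambda|_Z)$-module $\cE$. Then $F\mapsto R\pi_*(F\otimes^{\mathbb L}\cE)$ is an arrow $g\colon\Perf(Y)\to\cA$.

Extend $M_\eta\otimes_B\cE_\eta^\vee$ to a coherent $\Lambda^{\mathrm{op}}\boxtimes\cO_Y$-module $N$. As a bimodule, $N$ has the form $f^\star$, so $[g_\star\odot N]$ is a $\geo$-class. The complex
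\[
g_\star\odot N=R(\mathrm{id}\times\pi)_*\bigl(N\otimes^{\mathbb L}_{\cO_Y}\cE\bigr)
\]
lives on $X\times Z$. Its restriction to $X\times\eta$ is $M_\eta\otimes_BR\Gamma(\cE_\eta^\vee\otimes\cE_\eta)\cong M_\eta$. Hence $[M]-[g_\star\odot N]$ is an integral combination of classes of modules supported over proper closed subsets of $Z$. These are $\geo$-classes by induction.
\end{proof}

\appendix
\section{Review of $\cD$-modules on singular schemes}\label{sec:app}

Here $\kk$ has characteristic zero, and all schemes are separated and of finite type. We write $\DMod(X)$ for the cocomplete dg category of right crystals on $X$. For smooth $X$, it is the derived category of quasi-coherent right $\cD_X$-modules. Nothing in this appendix is new.

\begin{proposition}[{\cite{GR14}, \cite[Chapter 4]{GR17}, \cite[\S5]{DG13}}]\label{prop:Dfacts}\leavevmode
\begin{enumerate}
\item $\DMod(X)$ is compactly generated, with compact objects $\Dcoh{X}$. It depends only on $X_{\mathrm{red}}$.
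\item $X\mapsto\DMod(X)$ is a contravariant functor of $\infty$-categories, and the pullbacks $\pi^!$ preserve colimits.
\item For proper $\pi$, the functor $\pi^!$ has a left adjoint $\pi_*$. It satisfies base change with respect to all $!$-pullbacks.
\item Let $i\colon Z\to X$ be a closed immersion with open complement $j\colon U\to X$. Then $i_*$ is fully faithful, and $j^!$ identifies $\DMod(U)$ with the quotient of $\DMod(X)$ by the image of $i_*$. In particular, $i^!$ and $j^!$ are jointly conservative.
\end{enumerate}
\end{proposition}

\begin{proposition}\label{prop:descent}
Let $\pi\colon Y\to X$ be a proper morphism which is an isomorphism over the complement $U$ of a closed subscheme $Z$. Put $Z'=Z\times_XY$. Then the direct images induce an equivalence
\[
\Dcoh{Y}\sqcup_{\Dcoh{Z'}}\Dcoh{Z}\simeq\Dcoh{X}.
\]
\end{proposition}

\begin{proof}
Write $i\colon Z\to X$ and $\rho\colon Z'\to X$ for the natural maps. The pullbacks define a functor
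\[
R\colon\DMod(X)\to\DMod(Y)\times_{\DMod(Z')}\DMod(Z),
\]
which is conservative by Proposition~\ref{prop:Dfacts}~(4). Its left adjoint $L$ sends $M=(M_Y,M_{Z'},M_Z)$ to the pushout of
\[
\pi_*M_Y\leftarrow\rho_*M_{Z'}\to i_*M_Z.
\]
By base change, $i^!$ inverts the left-hand map. So the component $M_Z\to i^!LM$ of the unit is invertible. It follows that the component $M_Y\to\pi^!LM$ becomes invertible on $Z'$. It is also invertible on $\pi^{-1}(U)\cong U$, where the last two terms of the diagram vanish. Thus the unit is invertible, and $R$ is an equivalence.

A limit of presentable categories along right adjoints is the colimit along the left adjoints (\cite[\S5.5.3]{Lur09}). The direct images preserve compact objects, since their right adjoints preserve colimits. Ind-completion preserves colimits and reflects equivalences of idempotent complete categories (\cite[\S5.5.7]{Lur09}; see \cite{Coh13} for the comparison with $\Mor$). Hence the square of compact objects is a pushout.
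\end{proof}

\end{document}
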